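\documentclass[12pt]{amsart}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Plurisupported currents in K\"ahler classes]
{Every K\"ahler class contains a plurisupported current with Stein complement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\omega)$ be a compact K\"ahler manifold. First, we prove that outside a closed pluripolar set, $\omega$ has a global potential which is an exhaustion function. Hence every K\"ahler class contains a closed positive current whose support is pluripolar and has Stein complement, even when $X$ contains no hypersurface. This solves the existence problem for plurisupported currents arising from the work of Witt Nystr\"om, McCleerey and Tosatti. Second, we show that such currents are dense among the positive currents of every big class on a compact Hermitian manifold. Finally, we draw consequences for the weak convergence of complex Monge-Amp\`ere operators.
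\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n\geq1$, and let $\omega$ be a Hermitian form on it. For a smooth closed real $(1,1)$-form $\beta$, the closed positive currents in the Bott-Chern class $\{\beta\}$ are the currents $\beta_u:=\beta+dd^cu$ with $u\in\PSH(X,\beta)$. The class is \emph{big} if it contains a K\"ahler current, that is, a current $\geq c\,\omega$ with $c>0$.

Since \cite{DP04,BDPP13}, the nef and pseudoeffective cones have been studied largely through Monge-Amp\`ere equations and non-pluripolar products \cite{BEGZ10}. With these cones in view, Pang-Sun-Wang \cite{PSW24} considered classes with a bounded potential and positive volume on Hermitian manifolds. They proved that $L^1$-convergence of full mass potentials implies convergence in capacity, provided the Monge-Amp\`ere measures are dominated by one non-pluripolar measure.

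Projective manifolds have a second tool, of the opposite nature: an ample divisor $H$. The current $[H]$ lies in a K\"ahler class, its support is pluripolar, and $X\setminus H$ is Stein. Witt Nystr\"om \cite{WN19} used such a current to prove the transcendental Morse inequality of \cite{BDPP13} on projective manifolds. In ample rational classes, divisors also approximate every closed positive current \cite{De82,Gu99}. A general complex torus of dimension $n\geq 2$, however, contains no hypersurface.

Witt Nystr\"om observed that on a K\"ahler manifold one could replace $[H]$ by a closed positive current in a K\"ahler class that is supported on a pluripolar set. McCleerey \cite{Mc} studied these \emph{plurisupported} currents, but their existence remained unknown. Recently, Tosatti \cite{To26} proved the Morse inequality for differences of nef classes on K\"ahler manifolds by avoiding the question. He uses currents supported on Lebesgue null sets, which are typically unions of real hypersurfaces and are not pluripolar. He records the construction of plurisupported currents as open and apparently very hard.

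We show that they always exist, and that the complement of the support can be taken Stein. A \emph{K\"ahler potential} means a function $\varphi\in C^\infty(X,\mathbb R)$ with $\omega_\varphi>0$.

\begin{thm}\label{thm: main}
Let $(X,\omega)$ be a compact connected K\"ahler manifold. There is $u\in\PSH(X,\omega)$ such that $P:=\{u=-\infty\}$ is closed and
$$\omega+dd^cu=0\quad\text{on }X\setminus P.$$
In particular $\Supp\omega_u=P$, the function $-u$ is a smooth strictly plurisubharmonic exhaustion of $X\setminus P$, and $X\setminus P$ is Stein.

Moreover, given a K\"ahler potential $\varphi$, a nonempty finite set $F\subset X$ and $a>0$, one can arrange that $u\leq\varphi+a$ on $X$ and $u\geq\varphi$ on $F$.
\end{thm}

\begin{rem}
The proof uses potentials whose curvature vanishes above a smooth obstacle, and lowers the obstacle one coordinate ball at a time. Its approximation step adapts the $\bar\partial$-argument of Duval-Sibony \cite{DS95} and Guedj \cite{Gu99} for rational convexity. Nested constructions of pluripolar sets go back to Wermer \cite{We82} (see also \cite{Du10}), and the bump functions that start ours appear in \cite[Proposition 2.1]{To26}. The new ingredient is Proposition \ref{prop: key}. There we match the periods exactly, by using real combinations of local divisors. The gluing error is then $dd^c$-exact on the enlarged domain, and a second approximation removes it. No line bundle on $X$ is needed.
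\end{rem}

Call a closed positive current $\beta_u$ \emph{of Stein type} if $\Supp\beta_u=\{u=-\infty\}$ and the complement of this set is Stein. As an application, we extend the approximation by divisors to transcendental classes.

\begin{cor}\label{cor: main}
Let $\{\beta\}$ be a big class on a compact connected Hermitian manifold. Then every closed positive current in $\{\beta\}$ is a weak limit of currents of Stein type in $\{\beta\}$.
\end{cor}

\begin{rem}
In particular, the pseudoeffective cone of a compact K\"ahler manifold is the closure of the set of classes of currents of Stein type.

The corollary applies to the classes considered in \cite{PSW24} when $X$ is bimeromorphic to a K\"ahler manifold, since they are then big \cite{DP04}. We do not address their bigness on arbitrary Hermitian manifolds.

Bigness cannot be replaced by nefness. On a torus, take a nonzero constant form $\beta\geq0$ whose kernel has dense leaves. Every $\beta$-psh function is constant on each leaf, and hence constant by upper semicontinuity.
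\end{rem}

\begin{rem}
In Theorem \ref{thm: main}, the Stein manifold $S=X\setminus P$ behaves like an affine chart.
\begin{enumerate}
\item Plurisubharmonic functions that are locally bounded above extend across $P$. So $v\mapsto v+u$ identifies the psh functions on $S$ satisfying $v\leq-u+O(1)$ with $\PSH(X,\omega)$, as for the Lelong class of $\mathbb C^n\subset\mathbb P^n$.
\item Square integrable holomorphic functions extend across $P$ \cite{Si82}. Thus every compact K\"ahler manifold is Stein outside a closed $L^2$-negligible set.
\item By Stout's theorem \cite{St84}, every relatively compact domain of $S$ is biholomorphic to a domain in an affine algebraic manifold. Hence $X$ is algebraic in this sense outside an open set $\{u<-t\}$ of arbitrarily small capacity, although $X$ need not even have the homotopy type of a projective manifold \cite{Vo04}.
\end{enumerate}
\end{rem}

Cegrell's example \cite{Ce83} shows that the Monge-Amp\`ere operator is not $L^1$-continuous, which is why criteria like that of \cite{PSW24} need a domination hypothesis. Our currents show how strongly continuity fails without it, on every compact K\"ahler manifold.

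\begin{thm}\label{thm: MA}
Let $(X,\omega)$ be a compact connected K\"ahler manifold.
\begin{enumerate}
\item Let $\varphi\in\PSH(X,\omega)$ be bounded and let $g$ be any K\"ahler potential. There are uniformly bounded continuous $u_j\in\PSH(X,\omega)$ such that $u_j\to\varphi$ in $L^1$ and
$$\omega_{u_j}^k\longrightarrow\omega_\varphi\wedge\omega_g^{k-1}\quad\text{weakly},\qquad 1\leq k\leq n.$$
\item The functions $u$ for which $\omega_u$ is carried by $\{u=-\infty\}$ form a dense $G_\delta$ subset of $\PSH(X,\omega)$. For each of them, $\langle\omega_u^k\rangle=0$ for $1\leq k\leq n$.
\end{enumerate}
\end{thm}

\section{Preliminaries}

In this section $(X,\omega)$ is a compact connected K\"ahler manifold. We put $d^c=i(\bar\partial-\partial)$, so that $d^c\re f=d\im f$ for holomorphic $f$. Stein open sets are allowed to be disconnected or empty.

\subsection{Stein domains and the $\bar\partial$-equation}
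We use the following classical facts (see \cite{De12}).
\begin{enumerate}
\item[(S1)] A manifold with a smooth strictly psh exhaustion is Stein (Grauert). In particular, an open set $D\subset X$ is Stein if it carries a smooth strictly psh function $\sigma<0$ tending to $0$ at $\partial D$, because $-\log(-\sigma)$ is such an exhaustion.
\item[(S2)] On a Stein manifold, every smooth $\bar\partial$-closed $(0,1)$-form is $\bar\partial$ of a smooth function.
\item[(S3)] On a Stein manifold $W$, every class in $H^1(W,\mathbb C)$ contains a closed holomorphic $1$-form. Hence every $c\in H^1(W,\mathbb R)$ equals $[d^ck]$ for some pluriharmonic function $k$: represent $ic$ by such a form, and let $dk$ be its real part.
\end{enumerate}

\begin{lem}\label{lem: dbar}
Let $S'\Subset S''\Subset S$ be open subsets of $X$, with $S$ and $S''$ Stein. Let $\phi$ be a continuous psh function on $S$ and let $\eta>0$. There is a constant $C$ with the following property. For every $N\geq1$ and every smooth $\bar\partial$-closed $(0,1)$-form $\gamma$ on $S''$ with $|\gamma|\leq e^{N\phi}$, there is $v\in C^\infty(S'')$ such that
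$$\bar\partial v=\gamma\ \text{ on }S'',\qquad |v|\leq Ce^{N(\phi+\eta)}\ \text{ on }S'.$$
\end{lem}

\begin{proof}
Apply H\"ormander's $L^2$-estimate \cite[Chapter VIII]{De12} on $S''$ with the weight $2N\phi+\sigma$. Here $\sigma$ is a fixed large multiple of a smooth strictly psh function on $S$, so it is bounded on $S''$. We obtain a smooth solution with $\int_{S''}|v|^2e^{-2N\phi}\omega^n\leq C_1$, where $C_1$ does not depend on $N$ or $\gamma$.

Choose $r>0$ such that, in a fixed finite atlas, each ball $B(x,r)$ with $x\in S'$ lies in $S''$ and $\phi$ oscillates by at most $\eta$ on it. The Bochner-Martinelli formula, applied to a cutoff of $v$, gives
$$|v(x)|\leq C_r\Big(\|v\|_{L^2(B(x,r))}+\sup_{B(x,r)}|\bar\partial v|\Big).$$
Both terms are bounded by a constant times $e^{N(\phi(x)+\eta)}$.
\end{proof}

\subsection{Approximation with exact periods}
The point of the next lemma is that the error $\psi-h$ is the real part of a \emph{single-valued} holomorphic function.

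\begin{lem}\label{lem: approx}
Let $W\subset S$ be Stein open subsets of $X$, and let $S'\Subset S$ be open. Let $\phi$ be continuous and psh on $S$, and let $h\leq\phi$ be pluriharmonic on $W$. Assume that, for some $\delta>0$, the set
$$Z:=\{x\in W: h(x)\geq\phi(x)-2\delta\}$$
is closed in $S$. Put $G:=\{x\in W\cap S':h(x)>\phi(x)-\delta\}$.

Then for every $\ve>0$ there are a continuous function $\psi:S'\to[-\infty,+\infty)$ and a holomorphic function $H$ on $G$ such that
\begin{enumerate}
\item $\psi$ is pluriharmonic on $\{\psi>-\infty\}$;
\item $\psi\leq\phi+\ve$ on $S'$;
\item $\psi=h+\re H$ and $|H|\leq\ve$ on $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a Stein open set $S''$ with $S'\Subset S''\Subset S$. The set $Z\cap\overline{S''}$ is a compact subset of $W$. Choose $\xi\in C_c^\infty(W)$ with $0\leq\xi\leq1$ and $\xi=1$ near this set, and an open set $W'\Subset W$ containing $\Supp\xi$. Fix $0<\eta<\frac14\min(\delta,\ve)$.

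\textbf{Step 1.} We write $h$ as an average of functions with rational periods.

The image of $H_1(W',\mathbb Z)$ in $H_1(W,\mathbb Q)$ is finitely generated, since $W'$ is contained in a compact submanifold with boundary of $W$. Let $\gamma_1,\dots,\gamma_r$ be a $\mathbb Z$-basis of this image. It is linearly independent in $H_1(W,\mathbb R)$. By (S3), there are pluriharmonic functions $k_1,\dots,k_r$ on $W$ with $\frac1{2\pi}\int_{\gamma_l}d^ck_i=\delta_{il}$.

Let $p\in\mathbb R^r$ have coordinates $p_l=\frac1{2\pi}\int_{\gamma_l}d^ch$. Write
$$p=\sum_{j=0}^ra_jp^j,\qquad a_j>0,\quad\sum_ja_j=1,$$
where the points $p^j\in\mathbb Q^r$ are close to $p$. Set $h_j:=h+\sum_i(p^j_i-p_i)k_i$. Then $\sum_ja_jh_j=h$, and we may assume that $|h_j-h|\leq\eta$ on $W'$.

For all sufficiently divisible integers $N$, the periods of $Nd^ch_j$ on $W'$ lie in $2\pi\mathbb Z$. Hence there are $e_j\in\mathcal O(W')$ with $|e_j|=e^{Nh_j}$.

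\textbf{Step 2.} We correct $\xi e_j$ to a holomorphic function. Below, $C$ denotes constants independent of $N$.

On $S''\cap\Supp\bar\partial\xi$ we have $h<\phi-2\delta$. Therefore the form $\bar\partial(\xi e_j)$, extended by zero, satisfies
$$|\bar\partial(\xi e_j)|\leq Ce^{N(\phi-2\delta+\eta)}\quad\text{on }S''.$$
Lemma \ref{lem: dbar} gives $v_j$ with $\bar\partial v_j=\bar\partial(\xi e_j)$ and $|v_j|\leq Ce^{N(\phi-2\delta+2\eta)}$ on $S'$. The function $f_j:=\xi e_j-v_j$ is holomorphic, and $|f_j|\leq Ce^{N(\phi+\eta)}$ on $S'$. Thus
$$\psi:=\frac1N\sum_ja_j\log|f_j|$$
satisfies (1), and satisfies (2) for large $N$.

On $G$ we have $\xi=1$ and $|e_j|\geq e^{N(\phi-\delta-\eta)}$. So
$$|f_j/e_j-1|\leq Ce^{-N(\delta-3\eta)}\longrightarrow0$$
uniformly on $G$. With the principal branch of the logarithm, $H:=\frac1N\sum_ja_j\log(f_j/e_j)$ satisfies (3) for large $N$.
\end{proof}

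\subsection{Potentials that are flat above an obstacle}

\begin{defn}
For a K\"ahler potential $g$, let $\mathcal F(g)$ be the set of continuous functions $u:X\to\mathbb R$ such that $u\geq g$ on $X$ and $\omega+dd^cu=0$ on the open set $\{u>g\}$.
\end{defn}

\begin{lem}\label{lem: flat}
Every $u\in\mathcal F(g)$ is $\omega$-psh, and $\{u>g+t\}$ is Stein for every $t\geq0$.
\end{lem}

\begin{proof}
For $t>0$, the function $\max(u-t,g)$ is $\omega$-psh on $\{u>g\}$ and equals $g$ on $\{u<g+t\}$. It is therefore $\omega$-psh on $X$, and it tends uniformly to $u$ as $t\to0$.

On $\{u>g+t\}$ the function $\sigma=g+t-u$ is smooth and negative, and it tends to $0$ at the boundary. Since $dd^c\sigma=\omega_g>0$, (S1) applies.
\end{proof}

\begin{lem}\label{lem: linear}
Let $u\in\PSH(X,\omega)$ be bounded, and let $g$ be a K\"ahler potential with $(u-g)\,\omega_u=0$. Then $\omega_u^k=\omega_u\wedge\omega_g^{k-1}$ for $1\leq k\leq n$. This holds in particular for $u\in\mathcal F(g)$.
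\end{lem}

\begin{proof}
If the formula holds for $k$, then $(u-g)\,\omega_u^k=0$. The definition of the Bedford-Taylor product gives
$$\omega_u^{k+1}=\omega_g\wedge\omega_u^k+dd^c\big((u-g)\,\omega_u^k\big)=\omega_u\wedge\omega_g^k.$$
The lemma follows by induction.
\end{proof}

\section{Existence of plurisupported currents}

We keep the assumption that $(X,\omega)$ is compact, connected and K\"ahler. The main step towards Theorem \ref{thm: main} is the following proposition. It lowers the obstacle inside a coordinate ball, while changing the potential very little where it was already flat.

\begin{prop}\label{prop: key}
Let $g'\leq g$ be K\"ahler potentials such that $g-g'$ has compact support in a coordinate ball $B$. For every $u\in\mathcal F(g)$ and every $\ve>0$, there is $u'\in\mathcal F(g')$ such that
$$u'\leq u\ \text{ on }X,\qquad u'\geq u-\ve\ \text{ on }\{u\geq g+\ve\}.$$
\end{prop}

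\begin{proof}
Put $b:=\ve/7$ and $M:=\max_X(g-g')$. Fix $\tau\in(0,1)$ with
\begin{equation}\label{eq: tau}
\tau(M+3b)\leq b/2.
\end{equation}
Write $\omega=dd^c\rho$ on $B$. Choose $\chi\in C_c^\infty(B)$ with $0\leq\chi\leq1$, such that $\chi=1$ on an open set $B_0\supset\Supp(g-g')$. Choose an open set $B_1$ with $\Supp\chi\subset B_1\Subset B$. Let $\eta>0$ be a small number, to be fixed in Step 1.

\textbf{Step 1.} We extend $u$ over $B_0$, with a small curvature error.

Apply Lemma \ref{lem: approx}, with error $\eta$, to
\begin{gather*}
S=B,\qquad S'=B_1,\qquad W=B\cap\{u>g\},\\
\phi=\rho+\max(u,g+2b),\qquad h=\rho+u,\qquad\delta=b/2.
\end{gather*}
By Lemma \ref{lem: flat}, $\phi$ is psh, and $W$ is Stein as an intersection of two Stein open sets. The set $Z=B\cap\{u\geq g+b\}$ is closed in $B$. Let $\psi,H$ be the resulting functions and put $w:=\psi-\rho$. Then $\omega_w=0$ where $w$ is finite, and
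\begin{align*}
&w\leq\max(u,g+2b)+\eta&&\text{on }B_1,\\
&w=u+\re H,\quad|H|\leq\eta&&\text{on }G=B_1\cap\{u>g+3b/2\}.
\end{align*}

Let $U:=\{u>g+2b\}$. Define $u_1:U\cup B_0\to[-\infty,+\infty)$ by
$$u_1:=\begin{cases}u+\chi\re H&\text{on }U,\\ w&\text{on }B_0,\end{cases}$$
where $\chi H$ is extended by zero on $U\setminus\Supp\chi$. The two formulas agree on $U\cap B_0$. The function $u_1$ is continuous, it is smooth where it is finite, and
\begin{equation}\label{eq: u1}
|u_1-u|\leq\eta\ \text{ on }U,\qquad u_1\leq\max(u,g+2b)+\eta\ \text{ on }U\cup B_0.
\end{equation}

The set $G$ is a neighbourhood of the compact set $\overline U\cap\Supp\chi$, and it does not depend on $\eta$. The Cauchy estimates for $H$ therefore give a constant $C$, independent of $\eta$, such that
\begin{equation}\label{eq: error}
-C\eta\,\omega\leq\omega_{u_1}\leq C\eta\,\omega\quad\text{on }\{u_1>-\infty\}.
\end{equation}
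We now fix $\eta$ so small that
\begin{equation}\label{eq: eta}
\eta<\tau b/2,\qquad C\eta\,\omega<\omega_{g'},\qquad C\eta\,\omega\leq\tau\,\omega_g.
\end{equation}

\textbf{Step 2.} We show that
$$\Omega:=\{x\in U\cup B_0:u_1(x)>g'(x)+3b\}$$
is Stein, and that $\omega$ is $dd^c$-exact on it.

By \eqref{eq: u1} and continuity, $g'+3b\leq\max(u,g+2b)+\eta$ on $\overline\Omega$. At a point outside $U\cup B_0$ we have $u\leq g+2b$ and $g'=g$, so this inequality would give $b\leq\eta$. Hence $\overline\Omega\subset U\cup B_0$.

It follows that the negative function $\sigma:=g'+3b-u_1$ tends to $0$ at $\partial\Omega$. By \eqref{eq: error} and \eqref{eq: eta}, we have $dd^c\sigma=\omega_{g'}-\omega_{u_1}>0$ on $\Omega$. So $\Omega$ is Stein by (S1), and
$$L:=\{x\in\Omega:u_1(x)\geq g'(x)+4b\}$$
is compact.

Consider the $(0,1)$-form equal to $\bar\partial(\chi H)$ on $\Omega\cap U$ and to $0$ on $\Omega\cap B_0$. It is well defined, smooth and $\bar\partial$-closed on $\Omega$. By (S2) it equals $\bar\partial v$ for some $v\in C^\infty(\Omega)$. Set
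$$\rho_1:=\re v-u_1.$$
On $\Omega\cap U$ we have $\rho_1=\re(v-\chi H)-u$, with $v-\chi H$ holomorphic. On $\Omega\cap B_0$ we have $\rho_1=\re v-w$, with $v$ holomorphic. In both cases $dd^c\rho_1=\omega$. We shall not need any estimate on $v$ or $\rho_1$.

\textbf{Step 3.} We construct an $\omega$-psh function on $\Omega$ that exceeds $u_1$ by at most $b/2$ and equals $u$ on $\{u\geq g+7b\}$.

Put
$$\tilde u:=(1-\tau)u_1+\tau(g+6b)\quad\text{on }\Omega.$$
By \eqref{eq: error} and \eqref{eq: eta}, $\omega_{\tilde u}\geq\tau\omega_g-C\eta\,\omega\geq0$. The Stein open set $W_1:=\{u>g+4b\}$ is contained in $U\cap\Omega$, by \eqref{eq: u1}. On $W_1$ we have
$$|\tilde u-u-\tau(g+6b-u)|\leq\eta<\tau b/2.$$
Therefore
\begin{equation}\label{eq: compare}
\tilde u>u+\tau b/2\ \text{ on }W_1\cap\{u\leq g+5b\},\qquad\tilde u<u\ \text{ on }\{u\geq g+7b\}.
\end{equation}

Define $\hat u:=\max(u,\tilde u)$ on $W_1$ and $\hat u:=\tilde u$ on $\Omega\setminus W_1$. By \eqref{eq: compare}, $\hat u=\tilde u$ outside the compact subset $\{u\geq g+5b\}$ of $W_1$. Hence $\hat u$ is continuous and $\omega$-psh on $\Omega$. Also $\hat u=u$ on $\{u\geq g+7b\}$.

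On $\Omega$ we have $\tilde u-u_1=\tau(g+6b-u_1)\leq\tau(M+3b)$, and on $W_1$ we have $u-u_1\leq\eta$. So \eqref{eq: tau} gives
\begin{equation}\label{eq: hat}
\hat u\leq u_1+b/2\quad\text{on }\Omega.
\end{equation}

\textbf{Step 4.} We remove the curvature error.

Apply Lemma \ref{lem: approx} again, with error $\eta$, to
$$S=\Omega,\qquad W=W_1,\qquad\phi=\rho_1+\hat u,\qquad h=\rho_1+u,\qquad\delta=\tau b/4,$$
and to an open set $S'$ with $L\subset S'\Subset\Omega$. By \eqref{eq: compare}, the set $Z=\{x\in W_1:u\geq\hat u-\tau b/2\}$ is a closed subset of the compact set $\{u\geq g+5b\}$. So the hypotheses of the lemma hold.

Let $\psi_1$ be the resulting function and put $u_2:=\psi_1-\rho_1$ on $S'$. Then $\omega_{u_2}=0$ where $u_2$ is finite. Using \eqref{eq: hat} and the inclusion $\{u\geq g+7b\}\subset L$, we obtain
\begin{equation}\label{eq: u2}
u_2\leq\hat u+\eta<u_1+b\ \text{ on }S',\qquad|u_2-u|\leq\eta\ \text{ on }\{u\geq g+7b\}.
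\end{equation}

On $\partial L$ we have $u_1=g'+4b$. Hence $u_2-5b<g'$ near $\partial L$, and the function
$$u':=\begin{cases}\max(u_2-5b,\,g')&\text{on }L,\\ g'&\text{on }X\setminus L\end{cases}$$
belongs to $\mathcal F(g')$.

On $L$, \eqref{eq: u2} and \eqref{eq: u1} give
$$u_2-5b<u_1-4b\leq u+2b+\eta-4b<u.$$
Since also $g'\leq g\leq u$, we have $u'\leq u$ on $X$. Finally, on $\{u\geq g+7b\}$ we have $u'\geq u-\eta-5b\geq u-7b$.
\end{proof}

\begin{thm}[=Theorem \ref{thm: main}]\label{thm: existence}
Let $\varphi$ be a K\"ahler potential, let $F\subset X$ be a nonempty finite set, and let $a>0$. There is $u\in\PSH(X,\omega)$, with $u\leq\varphi+a$ on $X$ and $u\geq\varphi$ on $F$, such that $\omega_u$ is of Stein type and $-u$ is a strictly psh exhaustion of $\{u>-\infty\}$.
\end{thm}

\begin{proof}
\textbf{Step 1.} We choose the obstacles.

Let $\chi_1,\dots,\chi_m$ be a smooth partition of unity, with each $\chi_i$ compactly supported in a coordinate ball. For $l\geq0$ and $0\leq i<m$, put
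$$g_{lm+i}:=\varphi-lc-c(\chi_1+\dots+\chi_i).$$
Only $m$ different forms $\omega_{g_k}$ occur, so all the $g_k$ are K\"ahler potentials if $c>0$ is small. We have $g_0=\varphi$, and $g_k$ decreases uniformly to $-\infty$. Each difference $g_k-g_{k+1}$ is one of the functions $c\chi_i$.

\textbf{Step 2.} We choose the initial potential.

Take coordinate balls $B_x$ centred at the points $x\in F$, with disjoint closures, and write $\omega_\varphi=dd^c\rho_x$ near $\overline{B_x}$. Subtracting the real part of a holomorphic quadratic polynomial and shrinking $B_x$, we may assume that $\rho_x(x)=0$ and $\rho_x>0$ on $\overline{B_x}\setminus\{x\}$. After decreasing $a$, we may assume that $\rho_x>a$ on $\partial B_x$.

Set $u_0:=\varphi+\max(a-\rho_x,0)$ on each $B_x$, and $u_0:=\varphi$ elsewhere. Then $u_0\in\mathcal F(g_0)$ and $u_0\leq\varphi+a$, with equality on $F$.

\textbf{Step 3.} We pass to the limit.

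Put $r_k:=2^{-k-1}a$. Proposition \ref{prop: key} gives inductively $u_{k+1}\in\mathcal F(g_{k+1})$ with
$$u_{k+1}\leq u_k\ \text{ on }X,\qquad u_{k+1}\geq u_k-r_{k+1}\ \text{ on }\{u_k\geq g_k+r_{k+1}\}.$$
Let $E_k:=\{u_k>g_k+r_k\}$. These sets are open, and $F\subset E_0$. On $E_k$ we have
$$u_{k+1}\geq u_k-r_{k+1}>g_k+r_{k+1}\geq g_{k+1}+r_{k+1},$$
so $E_k\subset E_{k+1}$.

Let $u$ be the limit of the decreasing sequence $(u_j)$. On $E_k$ the convergence is uniform, and $u\geq u_k-r_k$. In particular $u\geq\varphi$ on $F$. By Lemma \ref{lem: flat}, it follows that $u\in\PSH(X,\omega)$. Also $u\leq u_0\leq\varphi+a$.

For $j\geq k$ we have $\omega_{u_j}=0$ on $E_k$. Hence $u$ is smooth and $\omega_u=0$ on $S:=\bigcup_kE_k$. On the closed set $P:=X\setminus S$ we have $u\leq g_k+r_k$ for all $k$, so $u=-\infty$ there. Thus $P=\{u=-\infty\}$. Since $u$ is smooth outside $\Supp\omega_u$, we get $\Supp\omega_u=P$.

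By upper semicontinuity, the sets $\{u\geq-t\}$ are compact subsets of $S$. So $-u$ is an exhaustion of $S$ with $dd^c(-u)=\omega$, and $S$ is Stein by (S1).
\end{proof}

\section{Approximation of currents in big classes}

In this section $(X,\omega)$ is a compact connected Hermitian manifold. We use Demailly's regularization theorem \cite{De92} in the following form. A K\"ahler current is a weak limit of cohomologous K\"ahler currents with analytic singularities. If all its Lelong numbers vanish, then its class contains a K\"ahler form. In a K\"ahler class, the K\"ahler forms are weakly dense among the closed positive currents (see also \cite{BK07}).

\begin{thm}[=Corollary \ref{cor: main}]\label{thm: density}
If $\{\beta\}$ is big, then the currents of Stein type are weakly dense among the closed positive currents in $\{\beta\}$.
\end{thm}

\begin{proof}
\textbf{Step 1.} Assume first that $\beta$ is a K\"ahler form.

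It suffices to approximate $\beta_\varphi$ when $\varphi$ is smooth and $\beta_\varphi>0$. Let $(x_i)$ be a dense sequence in $X$. By Theorem \ref{thm: existence}, there are currents $\beta_{w_j}$ of Stein type with
$$w_j\leq\varphi+1/j\ \text{ on }X,\qquad w_j(x_i)\geq\varphi(x_i)\ \text{ for }i\leq j.$$
The numbers $\sup_Xw_j$ are bounded, so $(w_j)$ is relatively compact in $L^1$ \cite{GZ17}. Let $w\in\PSH(X,\beta)$ be the limit of a subsequence. Then $w\leq\varphi$.

Along this subsequence, the sub-mean value inequality gives $w\geq\limsup w_j$ at every point. So $w(x_i)\geq\varphi(x_i)$ for all $i$, and upper semicontinuity yields $w\geq\varphi$ on $X$. Hence $w_j\to\varphi$ in $L^1$.

\textbf{Step 2.} Now let $\{\beta\}$ be big, and let $T\in\{\beta\}$ be closed and positive.

Taking convex combinations with a K\"ahler current and regularizing, we may assume that $T\geq c\,\omega$ with $c>0$, and that $T$ has analytic singularities. By Hironaka's theorem, there is a composition $\pi:Y\to X$ of blow-ups with smooth centres such that
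$$\pi^*T=R+[E].$$
Here $E$ is an effective $\mathbb R$-divisor, and $R\geq c\,\pi^*\omega$ is closed with bounded local potentials.

There is an effective $\mathbb R$-divisor $E'$, whose support is the exceptional locus of $\pi$, and a smooth form $\theta$ in the class of $[E']$, such that $c\,\pi^*\omega-s\theta>0$ for all small $s>0$ (see \cite[Lemma 3.5]{DP04}). Then $R-s\theta$ is a K\"ahler current with zero Lelong numbers, so its class is K\"ahler. By Step 1, it is the weak limit of cohomologous currents $R_{s,j}$ of Stein type on $Y$.

The closed positive current $R_{s,j}+[E]+s[E']$ lies in $\pi^*\{\beta\}$. Every $\pi^*\beta$-psh function is the pull-back of a $\beta$-psh function. So this current equals $\pi^*T_{s,j}$ for some $T_{s,j}=\beta+dd^cu_{s,j}\geq0$. Pushing forward, we find
$$\lim_{j\to\infty}T_{s,j}=T+s\,\pi_*([E']-\theta),$$
and the right-hand side tends to $T$ as $s\to0$.

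It remains to check that $T_{s,j}$ is of Stein type. The polar set of $u_{s,j}\circ\pi$ is
$$Q:=\Supp R_{s,j}\cup\Supp E\cup\Supp E',$$
and $\pi^*T_{s,j}$ vanishes outside $Q$. Since $Q$ contains the exceptional locus, $\pi$ maps $Y\setminus Q$ biholomorphically onto $X\setminus\pi(Q)$. Hence $\Supp T_{s,j}=\pi(Q)=\{u_{s,j}=-\infty\}$. Finally, $Y\setminus Q$ is the complement of a hypersurface in a Stein manifold, so it is Stein.
\end{proof}

\section{Weak limits of Monge-Amp\`ere operators}

We return to a compact connected K\"ahler manifold $(X,\omega)$, and give $\PSH(X,\omega)$ the $L^1$-topology. Recall from \cite{BEGZ10} that
$$\langle\omega_u^k\rangle=\lim_{t\to+\infty}\mathbf 1_{\{u>-t\}}\,\omega_{\max(u,-t)}^k.$$

\begin{thm}[=Theorem \ref{thm: MA}]
\leavevmode
\begin{enumerate}
\item For every bounded $\varphi\in\PSH(X,\omega)$ and every K\"ahler potential $g$, there are uniformly bounded continuous $u_j\in\PSH(X,\omega)$ with $u_j\to\varphi$ in $L^1$ and $\omega_{u_j}^k\to\omega_\varphi\wedge\omega_g^{k-1}$ for $1\leq k\leq n$.
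\item The functions $u$ for which $\omega_u$ is carried by $\{u=-\infty\}$ form a dense $G_\delta$ subset of $\PSH(X,\omega)$, and they satisfy $\langle\omega_u^k\rangle=0$ for $1\leq k\leq n$.
\end{enumerate}
\end{thm}

\begin{proof}
\textbf{Proof of (1).} Subtracting a constant from $g$, we may assume that $g\leq\varphi$. By Theorem \ref{thm: density}, there are $w_j\to\varphi$ in $L^1$ with $\omega_{w_j}$ of Stein type. Each $w_j$ is smooth outside its closed polar set, and tends to $-\infty$ at that set. Therefore $u_j:=\max(w_j,g)$ belongs to $\mathcal F(g)$.

These functions are uniformly bounded and converge in $L^1$ to $\max(\varphi,g)=\varphi$. By Lemma \ref{lem: linear},
$$\omega_{u_j}^k=\omega_{u_j}\wedge\omega_g^{k-1}\longrightarrow\omega_\varphi\wedge\omega_g^{k-1}.$$

\textbf{Proof of (2).} The set in question is the zero set of
$$I(u):=\int_Xe^u\,\omega_u\wedge\omega^{n-1}\geq0.$$
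It is dense by Theorem \ref{thm: density}.

Let $u_j\to u$ in $L^1$, and let $f>u$ be continuous. By Hartogs' lemma, $u_j\leq f$ for large $j$, so
$$\limsup_{j\to\infty}I(u_j)\leq\int_Xe^f\,\omega_u\wedge\omega^{n-1}.$$
Letting $f$ decrease to $u$ shows that $I$ is upper semicontinuous. Hence $\{I=0\}=\bigcap_{l\geq1}\{I<1/l\}$ is a $G_\delta$ set.

Finally, suppose that $I(u)=0$, and put $u_t:=\max(u,-t)$. On $\{u>-t\}$ we have $\omega_{u_t}=\omega_u=0$ by plurifine locality. Thus $(u_t+t)\,\omega_{u_t}=0$. Lemma \ref{lem: linear}, with $g=-t$, gives $\omega_{u_t}^k=\omega_{u_t}\wedge\omega^{k-1}$. This current has no mass on $\{u>-t\}$, so $\langle\omega_u^k\rangle=0$.
\end{proof}

\end{document}
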